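\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[equation]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\bH}{\mathbb H}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Distinct Distances in Hyperbolic Lattices]{On the Number of Distinct Distances in Hyperbolic Lattices}
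\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G<\SO_0(n,1)$ be a lattice and let $z,w\in\bH^n$. For $n\ge5$, we prove that the orbit $\G z$ determines only $e^{(1+o(1))R}$ distinct distances up to $R$ from $w$ if and only if $\G$ is arithmetic of simplest type and $z,w$ are rational points. The same holds for every $n\ge3$ when $w$ lies on a closed geodesic. This is a higher-dimensional counterpart, for distances, of the arithmeticity criteria conjectured by Sarnak and Schmutz for traces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $n\ge3$, and let $\G$ be a lattice, cocompact or not, in $G:=\SO_0(n,1)$. We use the hyperboloid model
$$
\bH^n=\{v\in\R^{n+1}:\ip vv=1,\ v_0>0\},\qquad
\ip uv=u_0v_0-u_1v_1-\dots-u_nv_n,
$$
in which $\cosh d(u,v)=\ip uv$, and put $o=(1,0,\dots,0)$. Given $z,w\in\bH^n$, we record the distances from $w$ to the orbit $\G z$, without multiplicity, in the set
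$$
\cD=\cD(z,w):=\{\cosh d(\g z,w):\g\in\G\}.
$$
For $z=w$, these distances are the lengths of the geodesic loops in $\G\backslash\bH^n$ based at $z$.

The number of $\g$ with $\cosh d(\g z,w)\le X$ is of order $X^{n-1}$; see \cite{LP}. The number of distinct values can be far smaller. For instance, if $\G$ consists of integer matrices, then $\cD(o,o)\subset\Z$. One would like to know whether such a collapse is always of arithmetic origin.

This question has been much studied for closed geodesics on surfaces. Luo and Sarnak \cite{LS} showed that the trace set of an arithmetic Fuchsian group has \emph{bounded clustering}, that is, boundedly many elements in each unit interval. Sarnak \cite{Sar} conjectured the converse, and Schmutz \cite{Sch} conjectured that linear growth of the trace set already suffices. Sarnak's conjecture was proved for non-uniform Fuchsian lattices by Geninska and Leuzinger \cite{GL}, and Hao \cite{Hao} treated non-uniform Kleinian lattices. Bogachev \cite{Bog} recently proved the related conjecture in which the trace set is assumed to be uniformly discrete. These works concern dimensions two and three. See \cite{LMc} for other proposed characterizations of arithmeticity by lengths, and \cite{LuM} for Erd\H os's distinct distances problem \cite{Erd} on hyperbolic surfaces.

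Our aim is to answer the question for $\cD$ in higher dimensions. We first fix some terminology. Set
\begin{equation}\label{eq:kappa}
D(X):=\#\big(\cD\cap[1,X]\big),\qquad
\kappa(z,w):=\limsup_{X\to\infty}\frac{\log D(X)}{\log X}.
\end{equation}
Let $k\subset\R$ be a totally real number field, and let $V_k$ be the $k$-span of a basis of $\R^{n+1}$. Suppose that a nonzero multiple $q$ of $\ip\cdot\cdot$ is $k$-valued on $V_k$, and is definite at every real place of $k$ other than the given one. The stabilizer in $G$ of an $\cO_k$-lattice in $V_k$ is then a lattice in $G$ \cite{BHC}. If $\G$ is commensurable with it, then $\G$ is \emph{arithmetic of simplest type}, and we call a point of $\bH^n$ \emph{rational} if it is a real multiple of a vector in $V_k$.

\begin{thm}\label{thm:1}
Let $\G<G$ be any lattice and let $z,w\in\bH^n$. Then $D(X)\ge X^{1-o(1)}$. Suppose moreover that $n\ge5$, or that
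\begin{equation}\label{eq:dep}
\G w\text{ has a linearly dependent subset with at most $n$ elements.}
\end{equation}
Then the following are equivalent:
\begin{enumerate}
\item[(a)] $\kappa(z,w)=1$;
\item[(b)] $D(X)\ll X$;
\item[(c)] $\cD(z,w)$ has bounded clustering;
\item[(d)] $\G$ is arithmetic of simplest type, and $z$ and $w$ are rational.
\end{enumerate}
\end{thm}

\begin{rmk}
Thus, whenever (d) fails, there is a $\delta>0$ such that $D(X)\ge X^{1+\delta}$ for arbitrarily large $X$. We do not obtain a value for $\delta$.
\end{rmk}

\begin{rmk}
For $n\ge5$, nothing is assumed about cusps, torsion, or totally geodesic submanifolds. When $n$ is even, every arithmetic lattice is of simplest type. When $n$ is odd there are other arithmetic lattices, and the theorem shows that they too have superlinearly many distances.
\end{rmk}

\begin{rmk}
The equivalence is false for $n=2$, where (b) holds for every lattice. We do not know whether \eqref{eq:dep} can be dropped for $n=3,4$. We make no claim about trace sets.
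\end{rmk}

Condition \eqref{eq:dep} holds at every point of a closed geodesic. This leads to a criterion valid in all dimensions $n\ge3$.

\begin{thm}\label{thm:2}
A lattice $\G<G$ is arithmetic of simplest type if and only if $\kappa(z,z)=1$ for some point $z$ on the axis of a loxodromic element of $\G$.
\end{thm}

\subsection{Outline}\label{sec:outline}\

The main task is to show that (a) implies (d). A specialization argument, given in \S\ref{sec:thm1}, reduces it to the case that
\begin{equation}\label{eq:alg}
\G,\ z,\text{ and }w\text{ have entries in a number field }F\subset\R.
\end{equation}
We assume \eqref{eq:alg} here and in \S\S\ref{sec:prelim}--\ref{sec:conj}.

Let $T\to\infty$ through the integers, and let $X$ be a fixed positive power of $T$. We write $f\lesssim g$ for $f\le T^{o(1)}g$, and $f\approx g$ for $f\lesssim g\lesssim f$. Sets may depend on $T$. Call $E\subset\G z$ \emph{$X$-large} if $|v|\lesssim X$ on $E$ and $\#E\gtrsim X^{n-1}$. Call $W\subset\G$ \emph{large} if $\|g\|\lesssim T$ on $W$ and $\#W\gtrsim T^{n-1}$.

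Following the preliminaries in \S\ref{sec:prelim}, we prove in \S\ref{sec:sum} that large sets have large sumsets. This uses a count of pairs of orbit points with a prescribed approximate sum, and does not require (a).

\begin{prop}\label{prop:sum}
For every $\eta>0$ there is an $r$ such that the $r$-fold sumset of any $X$-large set $E$ satisfies $\#(rE)\gtrsim X^{n+1-\eta}$.
\end{prop}

Next we choose coordinates. By the Borel density theorem, $\G w$ contains points $u_0,\dots,u_{n+1}$, any $n+1$ of which are linearly independent. Write $u_{n+1}=\sum_{i\le n}t_iu_i$ and put
\begin{equation}\label{eq:coord}
x_i(v):=t_i\ip v{u_i},\qquad 0\le i\le n.
\end{equation}
For $u\in\G w$, define $c_i(u)$ by $\ip vu=\sum_i c_i(u)x_i(v)$. Let $L\subset F$ be the field generated by all ratios $c_i(u)/c_j(u)$ with $c_j(u)\ne0$. From now on, matrix entries $g_{ab}$ refer to the coordinates \eqref{eq:coord}.

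For finite subsets of an abelian group, write $P\prec Q$ if $P$ is covered by $T^{o(1)}$ translates of $Q$. An \emph{approximate group} is a finite set $A=-A$ with $0\in A$ and $A+A\prec A$. In \S\ref{sec:approx} we turn the relation \eqref{eq:dep} into additive structure.

\begin{prop}\label{prop:struct}
Assume \textup{(a)} and \eqref{eq:dep}. There is a $c>0$ such that every $X$-large set has an $X$-large subset $E$ with $E\prec A^{n+1}$ in the coordinates \eqref{eq:coord}, where $A\subset\R$ is an approximate group satisfying:
\begin{enumerate}
\item[(i)] $\#A\approx X$, and $|x|\lesssim X$ on $A$;
\item[(ii)] $\lambda A\prec A$ for each fixed $\lambda\in L$;
\item[(iii)] if $Q\prec A$ lies in an interval of length $\rho\ge X^{1-c}$, then $\#Q\lesssim\rho$.
\end{enumerate}
\end{prop}

Entries of elements of $\G$ carry the approximate group at one scale to that at the next. In \S\ref{sec:sep} we deduce that they behave like integers, in the following sense. Call a polynomial \emph{even} if all its monomials have even degree.

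\begin{prop}\label{prop:sep}
Assume \textup{(a)} and \eqref{eq:dep}. There is a large set $W\subset\G$ with the following property. For each fixed even polynomial $f$ over $L$ in the entries of $s$ matrices, the nonzero values of $f$ on $W^s$ have absolute value $\gtrsim1$.
\end{prop}

In \S\ref{sec:conj} we pass from this information at the given real place to all the other places.

\begin{prop}\label{prop:conj}
Assume \textup{(a)} and \eqref{eq:dep}. Let $\sigma$ be a place of $F$ which does not lie over the place $L\subset\R$. Then $\G$ is bounded in $\GL_{n+1}(F_\sigma)$.
\end{prop}

Arithmeticity then follows as in the criteria of Vinberg \cite{Vin} and Takeuchi \cite{Tak}. Theorems \ref{thm:1} and \ref{thm:2} are proved in \S\ref{sec:thm1} and \S\ref{sec:thm2}.

\subsection{Notation}\

We write $|v|$ for the Euclidean norm and $\|g\|=e^{d(o,go)}$ for the operator norm, so $|v|\asymp e^{d(o,v)}$ on $\bH^n$. A vector $y$ is timelike if $\ip yy>0$. For a place $\sigma$, the absolute value $|\cdot|_\sigma$ is chosen to satisfy the triangle inequality, and $\|\cdot\|_\sigma$ is an operator norm. The notations $rE$ and $rE'$ denote iterated sumsets; for other scalars $\lambda A$ is a dilate. Constants in $\ll$, $\asymp$, and $O(\cdot)$ may depend on any \emph{fixed} object, meaning one independent of $T$. Our statements concern arbitrary families indexed by $T$. They therefore hold uniformly in auxiliary parameters, as one sees by making the worst choice for each $T$.

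\section{Preliminary Estimates}\label{sec:prelim}

This section gathers the counting, Diophantine, and additive facts used later. By the Borel density theorem, $\G$ is Zariski dense in $\SO(n,1)$. Hence its finite index subgroups and its commutator subgroup act absolutely irreducibly.

\subsection{Counting orbit points}\

An orbit of $\G$ is uniformly discrete. So the number of its points in a set is at most a constant times the volume of the unit neighborhood of that set. We call this the packing bound. It shows in particular that every $X$-large set has an $X$-large subset on which $|v|\approx X$.

\begin{lem}\label{lem:count}
There is a $c\in(0,1)$ for which the following holds. Let $\Omega\subset\G z$ with $|v|\approx X$ on $\Omega$, and let $\rho\ge X^{1-c}$.
\begin{enumerate}
\item[(i)] A Euclidean ball of radius $\rho$ contains $\lesssim\rho^n/X$ points of $\Omega$.
\item[(ii)] If $u\in\bH^n$ with $|u|\lesssim1$, and $I$ is an interval of length $\rho$, then $\#\{v\in\Omega:\ip vu\in I\}\lesssim\rho X^{n-2}$.
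\end{enumerate}
\end{lem}

\begin{proof}
Since $\bH^n$ is a Lipschitz graph over $\R^n$, a covering argument reduces both claims to $\rho=X^{1-c}$.

For (i) we thicken and unfold in the usual way; compare \cite{EM} and \cite[\S4]{KK}. Let $\delta=X^{-c}$. Let $\psi\ge0$ be a bump function of integral one supported in the $\delta$-neighborhood of the identity, and put $\Psi(g)=\sum_\g\psi(g\g)$. The representation $\pi$ of $G$ on $L^2(G/\G)$ has a spectral gap \cite{Bek}, so the decay of smooth matrix coefficients \cite[\S2.4]{KM} gives
$$
(\pi(g)\Psi,\Psi)\ll1+\delta^{-C}\|g\|^{-c_0}
$$
for some $C,c_0>0$. Take $c\le c_0/C$, so that this is $\lesssim1$ for $\|g\|\approx X$. On the other hand,
$$
(\pi(g)\Psi,\Psi)=\sum_{\g\in\G}\int_G\psi(g^{-1}h\g)\psi(h)\,dh.
$$
Each summand has integral one over $g\in G$, and vanishes unless $|gz-\g z|\ll\delta\|\g\|$. Suppose that our ball meets $\Omega$. The count is then at most the integral of $(\pi(g)\Psi,\Psi)$ over those $g$ for which $gz$ lies in a concentric ball of radius $\lesssim\rho$. The volume form of $\bH^n$ is $dv_1\cdots dv_n/v_0$, so this integral is $\lesssim\rho^n/X$.

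For (ii), apply an isometry of norm $\lesssim1$ taking $u$ to $o$. The points in question then lie within $O(\rho)$ of an $(n-1)$-sphere of radius $\lesssim X$. Hence they are covered by $\lesssim(X/\rho)^{n-1}$ balls of radius $\rho$, and (i) applies.
\end{proof}

The next two lemmas let us move between scales.

\begin{lem}\label{lem:prod}
If $W$ is large and $E$ is $X$-large, then $WE$ is $TX$-large.
\end{lem}

\begin{proof}
Let $m(v)$ be the number of $g\in W$ with $g^{-1}v\in E$. For such $g$, the point $go$ lies in $B(o,R_1)\cap B(v,R_2)$, where $e^{R_1}\approx T$ and $e^{R_2}\approx X$. A point at distance $b$ from the geodesic through $o$ and $v$, projecting to signed position $s$, is at distance $|s|+b+O(1)$ from $o$, and similarly for $v$. So the intersection lies in a ball of radius $\frac12(R_1+R_2-d(o,v))+O(1)$. By the packing bound,
$$
m(v)\lesssim(TX/|v|)^{(n-1)/2}.
$$
Summing over dyadic ranges of $|v|$ gives $\sum m(v)^2\lesssim(TX)^{n-1}$. Since $\sum m(v)\gtrsim(TX)^{n-1}$, the lemma follows from Cauchy--Schwarz.
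\end{proof}

\begin{lem}\label{lem:factor}
Let $E$ be $X$-large and $Y=X^\theta$, with $\theta\in(0,1)$ fixed. Then there are $g\in\G$ with $\|g\|\approx Y$ and an $X/Y$-large set $E'$ with $gE'\subset E$.
\end{lem}

\begin{proof}
We may assume that $|v|\approx X$ on $E$. Take a maximal $1$-separated subset of the sphere of radius $R=\log Y$ about $o$; it has $\asymp Y^{n-1}$ points. Assign each $v\in E$ to one of these points $p$, within distance $1$ of the place where $[o,v]$ crosses the sphere. Then $e^{d(p,v)}\lesssim X/Y$, so each $p$ receives $\lesssim(X/Y)^{n-1}$ points. Consequently $\gtrsim Y^{n-1}$ of the $p$ receive $\gtrsim(X/Y)^{n-1}$ points.

It suffices to find one such $p$ within $o(\log T)$ of a point $go$, $g\in\G$. We can then take for $gE'$ the set of points assigned to $p$. For cocompact $\G$ there is nothing to prove.

Otherwise fix a $\G$-invariant family of horoballs, at mutual distance at least $1$ and not containing $o$, whose complement has compact quotient. There are $O(e^{(n-1)s})$ horoballs within distance $s$ of $o$. Consider one at distance $s$. A point of our sphere, seen from $o$ at angle $\alpha$ from the center of this horoball, lies at depth
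$$
-s-\log(\cosh R-\sinh R\cos\alpha)
$$
in it. Depth at least $b$ thus forces $s\le R-b$ and $\alpha\ll e^{-(R+s+b)/2}$. Summing over $s$, the proportion of the sphere at depth at least $b$ in some horoball is $O(e^{-(n-1)b})$. So for a suitable $b=o(\log T)$, one of our points $p$ is within $b+O(1)$ of $\G o$.
\end{proof}

\subsection{Heights}\

As $\G$ is finitely generated, there is a finite set $S$ of places of $F$, containing the archimedean ones, such that $\G$, $z$, and $w$ have entries in $\cO_S$. We enlarge $S$ whenever further fixed elements of $F$ need to be integral. For each $\sigma\in S$,
\begin{equation}\label{eq:height}
\|\g\|_\sigma\ll\|\g\|^{O(1)}\qquad(\g\in\G).
\end{equation}
To see this, follow the segment $[o,\g o]$ through the horoballs above, if any. This gives $\g=\g_1\cdots\g_m$, where each factor lies in a fixed finite set or in one of finitely many cusp stabilizers, and
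$$
m+\sum_i\log\|\g_i\|\ll1+\log\|\g\|.
$$
A cusp stabilizer has a finite index unipotent subgroup $\Z^{n-1}$. Its entries are polynomials in the integer coordinates, and these coordinates are $O(\|\g_i\|)$. So \eqref{eq:height} holds for the factors, and hence for $\g$.

Say that $x\in\cO_S$ has \emph{polynomial height} if $|x|_\sigma\le T^{O(1)}$ for all $\sigma\in S$. We use the \emph{divisor bound}, valid in any fixed number field: a nonzero $m$ of polynomial height has $\lesssim1$ divisors of polynomial height. Indeed, the ideal $m\cO_S$ has $\lesssim1$ divisors. By the product formula, two generators of polynomial height of the same ideal differ by an $S$-unit of polynomial height, and there are $(\log T)^{O(1)}$ such units.

\begin{lem}\label{lem:circle}
Let $p\in\{z,w\}$, and let $y_1,\dots,y_{n-1}\in F^{n+1}$ be fixed and linearly independent, with $y_1$ timelike. On any set of points $v\in\G p$ with $|v|\lesssim X$, the map $v\mapsto(\ip v{y_i})_{i\le n-1}$ has fibers of size $\lesssim1$.
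\end{lem}

\begin{proof}
The orthogonal complement of the $y_i$ is a negative definite plane. Let $v'$ be the orthogonal projection of $v$ to it. Over a quadratic extension of $F$ we have $\ip{v'}{v'}=\ell_1(v)\ell_2(v)$, where the linear forms $\ell_1,\ell_2$ together determine $v'$. On a fiber, $v-v'$ is constant, so $\ell_1(v)\ell_2(v)$ is a constant $m$. If $m=0$, then $v'=0$. Otherwise apply \eqref{eq:height} and the divisor bound.
\end{proof}

Take the $y_i$ in $\G w$. Each $\ip v{y_i}$ then takes at most $D(CX)$ values on the $\asymp X^{n-1}$ points $v\in\G z$ with $|v|\le X$. Under \eqref{eq:alg}, we conclude that
\begin{equation}\label{eq:lower}
D(X)\ge X^{1-o(1)}.
\end{equation}

\begin{lem}\label{lem:gap}
Let $\sigma$ be a place of $F$. If $\|g\|_\sigma\lesssim1$ on some large set $W$, then $\G$ is bounded at $\sigma$.
\end{lem}

\begin{proof}
Suppose that $\G$ is unbounded in the group $H$ of $F_\sigma$-points of $\SO(n,1)$. By Furstenberg's lemma \cite[\S3.2]{Zim}, an unbounded subgroup of $H$ that preserves a probability measure on $\mathbb P^n(F_\sigma)$ has a finite index subgroup that acts reducibly. So $\G$ preserves no such measure. It follows that $\G$, acting by right translation, has no almost invariant unit vectors $f$ in $L^2(H)$. Otherwise we could push the measures $|f|^2dh$ forward by $h\mapsto h^{-1}\xi$, for a fixed $\xi\in\mathbb P^n(F_\sigma)$, and take a weak limit.

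Since $L^2(G/\G)$ has a spectral gap, induction from $\G$ to $G$ preserves the absence of almost invariant vectors \cite[III.1.11]{Mar}. The induced representation is the representation $\Pi$ of $G$ on $L^2((G\times H)/\G)$. As $G$ has rank one, there is a $c_1\in(0,1)$ such that
$$
|(\Pi(g)\Phi,\Phi)|\ll\|g\|^{-c_1}\|\Phi\|^2
$$
for all $\SO(n)$-invariant $\Phi$.

Put $U=\{g\in G:\|g\|\le2\}$ and $H_\Delta=\{h\in H:\|h\|_\sigma\le\Delta\}$, where $\Delta=2\max_W\|g\|_\sigma\lesssim1$. Take
$$
\Phi(g,h)=\sum_{\g\in\G}\mathbf 1_U(g\g)\mathbf 1_{H_\Delta}(h\g).
$$
Unfolding gives
$$
(\Pi(g)\Phi,\Phi)=\sum_{\g\in\G}\vol(U\cap gU\g^{-1})\vol(H_\Delta\cap H_\Delta\g^{-1}).
$$
In particular $\|\Phi\|^2\ll\vol(H_\Delta)\ll\Delta^{O(1)}\lesssim1$. For $\g\in W$, the second factor is at least $\vol(H_2)>0$. The first has integral $\vol(U)^2$ and is supported in $\|g\|\le4\|\g\|$. Integrating over $g$, we get $\#W\lesssim T^{n-1-c_1}$, a contradiction.
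\end{proof}

\begin{lem}\label{lem:L}
In the coordinates \eqref{eq:coord}, each $\g\in\G$ is a scalar multiple of a matrix over $L$. So is the Gram matrix $J$ of $\ip\cdot\cdot$.
\end{lem}

\begin{proof}
The points of $\G w$ define $L$-points of the dual projective space, and $u_0,\dots,u_{n+1}$ define its standard frame. Each $\g$ sends this frame to a frame of $L$-points, which proves the first claim. Commutators in $\G$ therefore have entries in $L$. The symmetric forms that they preserve are cut out by linear equations over $L$. By absolute irreducibility, these forms are the multiples of $J$.
\end{proof}

\subsection{Sumsets}\

The relation $\prec$ is transitive. If $A$ is an approximate group and $P,Q\prec A$, then $P\pm Q\prec A$. We need two standard results from \cite[Chapter 2]{TV}.

The first is the Balog--Szemer\'edi--Gowers theorem, combined with the sumset estimates of Pl\"unnecke and Ruzsa.

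\begin{lem}\label{lem:BSG}
Let $P,Q\subset\R$ have $\lesssim X$ elements. Suppose that $\gtrsim X^2$ pairs in $P\times Q$ have their sum in a set of size $\lesssim X$. Then there is a $P'\subset P$ with $\#P'\approx X$ such that $P'-P'$ is an approximate group of size $\approx X$.
\end{lem}

The second is Ruzsa's covering lemma: $P$ is covered by at most $\#(P+Q)/\#Q$ translates of $Q-Q$. For approximate groups $A$ and $A'$, it shows that
\begin{equation}\label{eq:sym}
A\prec A'\ \text{ and }\ \#A\approx\#A'\qquad\Longrightarrow\qquad A'\prec A.
\end{equation}

\section{Estimating Sumsets}\label{sec:sum}

We now prove Proposition \ref{prop:sum}. Let $c$ be as in Lemma \ref{lem:count}, and put
$$
Y=X^{c/2},\qquad\rho=X^{1-c}=X/Y^2.
$$
Tile $\R^{n+1}$ by cubes of side $\rho$.

\begin{lem}\label{lem:pairs}
If $E$ is $X$-large, then $E+E$ meets $\gtrsim Y^{2(n+1)}$ cubes.
\end{lem}

\begin{proof}
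We may assume that $|v|\approx X$ on $E$. By the packing bound, a sector at $o$ of angle $\alpha\gtrsim1$ contains $\ll(\alpha\max_E|v|)^{n-1}$ points of $E$. So for a suitable $\alpha\gtrsim1$, at least half of the pairs $(v,v')\in E^2$ subtend an angle at least $\alpha$ at $o$. Call these pairs good. The sum $s=v+v'$ of a good pair satisfies $\ip ss=2+2\ip v{v'}\approx X^2$.

Fix a cube containing the sum $s_0$ of a good pair, and put $u=s_0/\ip{s_0}{s_0}^{1/2}$. Then $u\in\bH^n$ and $|u|\lesssim1$. Suppose that $s=v+v'$ lies in the same cube. The identity
$$
\ip vs=\tfrac12\ip ss
$$
confines $\ip vu$ to an interval of length $\lesssim\rho$. By Lemma \ref{lem:count}, there are $\lesssim\rho X^{n-2}$ choices for $v$, and then $\lesssim\rho^n/X$ choices for $v'$. Each cube thus accounts for
$$
\lesssim\rho^{n+1}X^{n-3}=Y^{-2(n+1)}X^{2(n-1)}
$$
of the $\gtrsim X^{2(n-1)}$ good pairs.
\end{proof}

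\begin{proof}[Proof of Proposition \ref{prop:sum}]
Take $g$ and $E'$ from Lemma \ref{lem:factor}, and fix $r\ge1$. The set $rE'-rE'$ lies in a Euclidean ball about $0$ of radius $\approx X/Y$. Let $\cE$ be the image of this ball under $g$. The singular values of $g$ are $\|g\|,1,\dots,1,\|g\|^{-1}$. So $\cE$ has volume $\approx(X/Y)^{n+1}$, and its shortest axis is $\approx\rho$. Every translate of $\cE$ therefore meets $\lesssim Y^{n+1}$ cubes.

Let $\Sigma$ be a maximal subset of $E+E$ in which no two distinct elements differ by an element of $\cE$. Then $E+E\subset\Sigma+\cE$, and Lemma \ref{lem:pairs} gives $\#\Sigma\gtrsim Y^{n+1}$. The sets $s+g(rE')$, for $s\in\Sigma$, are disjoint subsets of $(r+2)E$. Hence
$$
\#\big((r+2)E\big)\gtrsim Y^{n+1}\,\#(rE').
$$
The set $E'$ is $X^{1-c/2}$-large, so we may repeat the argument. After $j$ steps,
$$
\#\big((2j+1)E\big)\gtrsim X^{(n+1)(1-(1-c/2)^j)},
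$$
and it remains to take $j$ large.
\end{proof}

We will use the proposition in the following form.

\begin{cor}\label{cor:extend}
Let $E$ be $X$-large, and suppose that $E\prec\cA$, where $\cA\subset\R^{n+1}$ is an approximate group of size $\lesssim X^{n+1}$. Let $\phi$ be a linear map, which may depend on $T$, and let $\cB$ be an approximate group. If $\phi(E)\prec\cB$, then $\phi(\cA)\prec\cB$.
\end{cor}

\begin{proof}
Given $\eta>0$, take $r$ from Proposition \ref{prop:sum}. We have $\#(\cA+rE)\lesssim X^{n+1}$. By Ruzsa's covering lemma, $\cA$ is covered by $\lesssim X^\eta$ translates of $rE-rE$. Since $\phi(rE-rE)\prec\cB$, the set $\phi(\cA)$ is covered by $\lesssim X^\eta$ translates of $\cB$. This holds for every $\eta>0$.
\end{proof}

\section{Finding Approximate Groups}\label{sec:approx}

In this section and the next two, we assume (a), so that $D(X)\lesssim X$. We first explain why \eqref{eq:dep} need not be assumed when $n\ge5$: an orbit with few distances has many points on a single two-sphere.

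\begin{lem}\label{lem:five}
The orbit $\G w$ contains five distinct points that are linearly dependent. This does not require \eqref{eq:alg}.
\end{lem}

\begin{proof}
Fix linearly independent $z_1,\dots,z_{n-2}\in\G z$. On the $\asymp X^{n-1}$ points $u\in\G w$ with $|u|\le X$, the vector $(\ip u{z_i})_i$ takes $\lesssim X^{n-2}$ values. So for large $X$, some fiber contains five points. A fiber lies in an affine space of dimension three, whose linear span has dimension at most four.
\end{proof}

From now until the end of \S\ref{sec:conj}, we also assume \eqref{eq:dep}.

\begin{lem}\label{lem:one}
Fix $u\in\G w$. Every $X$-large set $E$ has an $X$-large subset $E'$ with $\ip{E'}u\prec A_u$. Here $A_u$ is an approximate group of size $\approx X$, on which $|x|\lesssim X$.
\end{lem}

\begin{proof}
Choose a minimal dependent subset $\{y_0,\dots,y_j\}$ of the set in \eqref{eq:dep}. Two distinct points of $\bH^n$ are independent, so $2\le j\le n-1$. Translating by an element of $\G$, we may assume that $y_1=u$. Thus
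\begin{equation}\label{eq:rel}
y_0=b_1y_1+\dots+b_jy_j,\qquad b_i\ne0.
\end{equation}
Extend $y_1,\dots,y_j$ to independent points $y_1,\dots,y_{n-1}$ of $\G w$, and put $a_i(v)=\ip v{y_i}$. Each $a_i$ takes $\lesssim X$ values on $E$. After discarding at most half of $E$, we may assume that every value of $a_1$ on $E$ is taken $\gtrsim X^{n-2}$ times.

By Lemma \ref{lem:circle}, the vector $(a_1,\dots,a_{n-1})$ takes $\gtrsim X^{n-1}$ values on $E$. So for some fixed value of $(a_3,\dots,a_{n-1})$, depending on $T$, there are $\gtrsim X^2$ pairs $(a_1,a_2)$. For these pairs, \eqref{eq:rel} places $b_1a_1+b_2a_2$ in a single translate of $a_0(E)$. Lemma \ref{lem:BSG} gives $P\subset a_1(E)$ with $\#P\approx X$, such that $A_u:=P-P$ is an approximate group of size $\approx X$. The set $E'=\{v\in E:a_1(v)\in P\}$ is $X$-large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:struct}]
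Fix a finite set $U\subset\G w$ containing $u_0,\dots,u_{n+1}$, such that the ratios $c_i(u)/c_j(u)$ with $u\in U$ generate $L$. Apply Lemma \ref{lem:one} successively to each $u\in U$. We obtain an $X$-large subset $E$, with $|v|\approx X$ on $E$, such that $\ip Eu\prec A_u$ for all $u\in U$.

Put $A_i=t_iA_{u_i}$. Then $E\prec A_0\times\dots\times A_n$, and this product is an approximate group of size $\approx X^{n+1}$. Apply Corollary \ref{cor:extend} to the functional $\ip\cdot u=\sum c_i(u)x_i$. Together with \eqref{eq:sym}, it gives
\begin{equation}\label{eq:comm}
c_i(u)A_i\prec A_u\prec c_i(u)A_i\qquad\text{whenever }u\in U\text{ and }c_i(u)\ne0.
\end{equation}
For $u=u_{n+1}$, all $c_i(u)$ equal $1$. So, with $A:=A_0$, we have $A_i\prec A\prec A_i$ for every $i$. Hence $E\prec A^{n+1}$, and (i) holds.

The fixed numbers $\lambda$ with $\lambda A\prec A$ form a ring, a familiar device in sum-product theory \cite{BKT}. By \eqref{eq:sym} this ring is a field, and by \eqref{eq:comm} it contains our generators of $L$. This proves (ii).

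For (iii) we may assume that $\rho\le X$. By Lemma \ref{lem:count}(ii), the set $x_0(E)$ contains $\gtrsim X/\rho$ points at mutual distance greater than $\rho$. The translates of $Q$ by these points are disjoint, and they lie in $Q+x_0(E)\prec A$. Thus $\#Q\cdot X/\rho\lesssim X$.
\end{proof}

\section{Separating Polynomial Values}\label{sec:sep}

To prove Proposition \ref{prop:sep}, we apply Proposition \ref{prop:struct} at a chain of scales, and arrange for a single set $W$ to serve at every step.

\begin{lem}\label{lem:chain}
Fix positive integers $m,l$, and put $X_j=T^{m+j}$. There are a large set $W$ and approximate groups $A_0,\dots,A_l$, with $A_j$ satisfying \textup{(i)--(iii)} of Proposition \ref{prop:struct} at scale $X_j$, such that
\begin{align}
g_{ab}A_j&\prec A_{j+1}\qquad(0\le j<l),\label{eq:step}\\
A_j&\prec A_{j+2}\qquad(0\le j<l-1).\label{eq:nest}
\end{align}
Here \eqref{eq:step} holds uniformly for all entries of all $g\in W$.
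\end{lem}

\begin{proof}
Start with $W_0=\{g\in\G:\|g\|\le T\}$ and an $X_0$-large set $E_0\prec A_0^{n+1}$ from Proposition \ref{prop:struct}. Suppose that $W_j$, $E_j$, and $A_j$ have been found. By Lemma \ref{lem:prod} and Proposition \ref{prop:struct}, there is an $X_{j+1}$-large set
$$
E_{j+1}\subset W_jE_j\qquad\text{with}\qquad E_{j+1}\prec A_{j+1}^{n+1}.
$$
There are $\gtrsim(TX_j)^{n-1}$ pairs $(g,v)\in W_j\times E_j$ with $gv\in E_{j+1}$. Let $W_{j+1}$ consist of those $g\in W_j$ that occur in at least half the average number of pairs. Then $W_{j+1}$ is large, and $E_j\cap g^{-1}E_{j+1}$ is $X_j$-large, uniformly for $g\in W_{j+1}$. Corollary \ref{cor:extend}, with $\phi=g$, gives
$$
g\big(A_j^{n+1}\big)\prec A_{j+1}^{n+1}.
$$
Restrict to one coordinate axis and project to another. This proves \eqref{eq:step} for $W=W_l$.

Now pick $g\in W$ and a nonzero entry $J_{a'b'}$ of the Gram matrix. As $g$ preserves the form,
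$$
1=\sum_{a,b}\frac{J_{ab}}{J_{a'b'}}\,g_{aa'}\,g_{bb'}.
$$
The coefficients lie in $L$ by Lemma \ref{lem:L}. Multiply by $A_j$, and use \eqref{eq:step} twice together with (ii). This proves \eqref{eq:nest}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
Fix an even $l$, and choose $m$ so large that $X_l^{1-c}\le X_0/T$. Let $W$ be as in Lemma \ref{lem:chain}. Let $x\ne0$ be a value on $W^s$ of a fixed even polynomial over $L$ of degree at most $l$.

If $y$ is a term of degree $2e$ in this polynomial, then $yA_0\prec A_{2e}\prec A_l$, by (ii), \eqref{eq:step}, and \eqref{eq:nest}. Adding the terms gives $xA_0\prec A_l$. The set $xA_0$ has $\approx X_0$ elements and diameter $\lesssim|x|X_0$. So (iii) yields
$$
X_0\lesssim|x|X_0+X_l^{1-c}\le(|x|+T^{-1})X_0,
$$
and hence $|x|\gtrsim1$.

It remains to remove the dependence of $W$ on $l$. Enumerate the countably many even polynomials over $L$. Let $l=l(T)$ tend to infinity so slowly that the corresponding set $W$ has the following properties:
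\begin{itemize}
\item $\#W\ge T^{n-1-1/l}$;
\item each of the first $l$ polynomials, if of degree at most $l$, has all its nonzero values at least $T^{-1/l}$ in absolute value.
\end{itemize}
This family $W$ is as required.
\end{proof}

\section{Bounding the Conjugates}\label{sec:conj}

Here we prove Proposition \ref{prop:conj}. Let $W$ be as in Proposition \ref{prop:sep}, and enlarge $S$ to contain $\sigma$.

A \emph{polynomial set} is a set $Q\subset F$, depending on $T$, whose elements are values on $W$ of finitely many fixed even polynomials over $L$. Subsets, unions, sumsets, and product sets of polynomial sets are polynomial sets. So are their dilates by fixed elements of $L$. Applying Proposition \ref{prop:sep} to $Q-Q$, we see that
\begin{equation}\label{eq:sep}
\text{every polynomial set is $T^{-o(1)}$-separated in $\R$.}
\end{equation}

For $t>0$, define
$$
h(t):=\sup_Q\ \limsup_{T\to\infty}\frac{\log\max_{x\in Q}|x|_\sigma}{\log T},
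$$
the supremum being over polynomial sets on which $|x|\lesssim T^t$. The function $h$ is non-negative and non-decreasing. Squaring shows that
\begin{equation}\label{eq:square}
h(2t)\ge2h(t).
\end{equation}
We will show that $h$ is finite and constant, and hence zero.

\begin{lem}\label{lem:dense}
For each $t>0$, there is a polynomial set $Q_t\subset[-T^t,T^t]$ with $\#Q_t\gtrsim T^t$, whose elements have polynomial height.
\end{lem}

\begin{proof}
Choose independent timelike vectors $y_1,\dots,y_{n-1}$ whose coordinates \eqref{eq:coord} are rational numbers. Then
$$
x_0(gy_i)=t_0\ip{g^{-1}u_0}{y_i}
$$
is a rational linear form in the entries of $g$. By Lemma \ref{lem:circle}, one of these $n-1$ forms takes $\gtrsim T$ values on $W$. These values are $\lesssim T$ in absolute value, and have polynomial height by \eqref{eq:height}.

Fix an even integer $e\ge t$. By the divisor bound, there are $\gtrsim T^e$ distinct products of $e$ such nonzero values. All are $\lesssim T^e$ in absolute value, so some interval of length $T^t$ contains $\gtrsim T^t$ of them. Subtract one of these from all the others.
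\end{proof}

\begin{lem}\label{lem:finite}
We have $h(t)<\infty$.
\end{lem}

\begin{proof}
Let $x$ belong to a polynomial set on which $|x|\lesssim T^t$. The numbers $ax+b$, with $a,b\in Q_{t+1}$, lie in a polynomial set and are $\lesssim T^{2t+1}$ in absolute value. By \eqref{eq:sep}, they take $\lesssim T^{2t+1}$ values. There are $\gtrsim T^{2t+2}$ pairs $(a,b)$, so for large $T$ two pairs give the same value. Thus
$$
x=\frac{b'-b}{a-a'},\qquad a,a',b,b'\in Q_{t+1},\quad a\ne a'.
$$
By the product formula, $|x|_\sigma\le T^{C}$, where $C$ depends only on $Q_{t+1}$ and not on the polynomial set containing $x$.
\end{proof}

\begin{lem}\label{lem:net}
Put $Z=T^t$. There is a polynomial set $Q'$ such that, for large $T$, every real $y$ with $|y|\le Z^{7/4}$ lies within $O(Z)$ of $Q'$.
\end{lem}

\begin{proof}
By \eqref{eq:sep}, the set $Q_t$ has a $1$-separated subset $P$ of size $\delta Z$, with $\delta\approx1$. Let $\mu$ be the uniform probability measure on $Z^{-1}(P+[-\frac12,\frac12])$. It is supported in $[-2,2]$ and has density at most $\delta^{-1}$. By Cauchy--Schwarz and Plancherel,
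$$
\left|\iint e^{2\pi i\xi ab}\,d\mu(a)\,d\mu(b)\right|\le\delta^{-1}|\xi|^{-1/2}.
$$
Let $\nu$ be the law of
\begin{equation}\label{eq:six}
a_1b_1+a_2b_2+a_3b_3-a_4b_4-a_5b_5-a_6b_6,
\end{equation}
where the twelve variables are independent with law $\mu$. Then
$$
0\le\widehat\nu(\xi)\le\min(1,\delta^{-6}|\xi|^{-3}).
$$
So $\nu$ has a continuous density, which is largest at $0$ and has derivative $O(\delta^{-6})$. As $\nu$ is supported in $[-24,24]$, the density at $0$ is at least $1/48$. It is therefore positive on an interval about $0$ of radius $\gg\delta^6\gtrsim1$.

Let $Q'$ be the set of values of \eqref{eq:six} with all variables in $P$. It lies within $O(Z)$ of every point of $Z^2\operatorname{supp}\nu$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conj}]
The restriction of $\sigma$ to $L$ differs from the place $L\subset\R$. By weak approximation, there is a fixed $\lambda\in L$ with
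$$
|\lambda|\le1,\qquad|\lambda|_\sigma\ge2.
$$
Fix $t>0$, and put $Z=T^t$ and $I=[-Z^{7/4},Z^{7/4}]$. By Lemma \ref{lem:net}, there is a map $\varphi:I\to Q'$ with $\varphi(y)=y+O(Z)$.

Let $Q$ be any polynomial set on which $|x|\lesssim Z^{3/2}$. The numbers
$$
\varphi(\lambda y)-\lambda\varphi(y)\quad(y\in I),\qquad\qquad x-\varphi(x)\quad(x\in Q)
$$
form a polynomial set, and all are $O(Z)$. So their largest $\sigma$-absolute value $M$ is at most $T^{h(t)+o(1)}$. Let $M'$ be the maximum of $|\varphi(y)|_\sigma$ on $I$; it exists because $Q'$ is finite. At a point $y$ where it is attained,
$$
2M'\le|\lambda\varphi(y)|_\sigma\le|\varphi(\lambda y)|_\sigma+M\le M'+M.
$$
Thus $M'\le M$, and $|x|_\sigma\le2M$ on $Q$.

We have shown that $h(3t/2)\le h(t)$ for every $t>0$. Applying this twice gives $h(2t)\le h(t)$. By \eqref{eq:square} and Lemma \ref{lem:finite}, we get $h(t)=0$.

The squares of the entries of the elements of $W$ form a polynomial set on which $|x|\lesssim T^2$. Hence $\|g\|_\sigma\lesssim1$ on $W$, and Lemma \ref{lem:gap} completes the proof.
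\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

Since $n\ge3$, we may conjugate $\G$ so that its entries lie in a number field $F_0\subset\R$. See \cite[Chapter VII]{Rag} and \cite{GR}, and \cite[Chapter 3]{MR} for $n=3$. We treat algebraic base points first, then general ones, and finally the converse implications.

\subsection{Algebraic base points}\label{sec:algebraic}\

Assume \eqref{eq:alg} and (a). By Lemma \ref{lem:five}, condition \eqref{eq:dep} holds in every case covered by the theorem, so Proposition \ref{prop:conj} applies.

Let $V_L$ be the set of vectors whose coordinates \eqref{eq:coord} lie in $L$. By Lemma \ref{lem:L}, a multiple $q$ of the form is $L$-valued on $V_L$, and each $\g\in\G$ equals $s_\g M_\g$ with $s_\g\in\R^\times$ and $M_\g\in\GL(V_L)$. As $\g$ preserves $q$, we have $s_\g^2\in L$. So $\g\mapsto s_\g L^\times$ is a homomorphism to a group of exponent two. Its kernel $\G_0=\G\cap\GL(V_L)$ has finite index, because $\G$ is finitely generated. By Proposition \ref{prop:conj}, $\G_0$ is bounded at every place of $L$ other than the given real place.

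We claim that $L=\Q(\tr\G_0)$. Otherwise some embedding $L\to\C$ other than the inclusion fixes every trace. It defines a different place, at which the traces of $\G_0$ are unbounded. This is a contradiction.

Now let $\tau:L\to\C$ be any embedding other than the inclusion. The eigenvalues of an element of the bounded orthogonal group $\tau(\G_0)$ lie on the unit circle and are closed under inversion. So its trace is real, and by the claim $\tau(L)\subset\R$. Being bounded, $\tau(\G_0)$ preserves a definite form. By absolute irreducibility, this form is a multiple of $\tau(q)$. Thus $L$ is totally real, and $q$ is definite at all the other real places.

Boundedness at the finite places shows that $\G_0$ preserves an $\cO_L$-lattice in $V_L$. The stabilizer in $G$ of this $\cO_L$-lattice is discrete and contains the lattice $\G_0$, necessarily with finite index. So $\G$ is arithmetic of simplest type, with $k=L$. The functional $\ip\cdot w$ is proportional to one defined over $L$, so $w$ is rational.

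To treat $z$, write $z=\sum s_jz_j$, with $z_j\in V_L$ and with the $s_j\in\R$ linearly independent over $L$. Let $U$ be the real span of the $z_j$; it contains $z$. For $v\in\G_0w$ and $\g\in\G_0$, all the numbers $\ip v{\g z_j}$ lie in one fixed real multiple of $L$. So they are determined by $\ip v{\g z}$. For fixed $\g$, the restriction of $\ip v\cdot$ to $\g U$ therefore takes $\lesssim X$ values when $|v|\le X$.

Suppose that $\dim U\ge2$. By irreducibility, some sum of at most $n-2$ translates $\g U$ has dimension at least $n-1$. This sum is defined over $F$ and contains a timelike vector of $F^{n+1}$. Lemma \ref{lem:circle} then gives $X^{n-1}\lesssim X^{n-2}$, which is false. Hence $\dim U=1$, and $z$ is rational. This proves (d).

We record one more fact. We have $L=\Q(\tr\G_0)\subset F_0$, and by Burnside's theorem $\End(V_L)$ is the $L$-span of $\G_0$. So in the standard coordinates, $\End(V_L)$ consists of matrices over $F_0$. Each rational line is the image of a rank one element of this algebra. Thus $z$ and $w$ are multiples of vectors in $F_0^{n+1}$, and
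\begin{equation}\label{eq:degree}
\text{each coordinate of $z$ and $w$ has degree at most $2[F_0:\Q]$.}
\end{equation}

\subsection{Transcendental base points}\

Suppose that some coordinate $t$ of $p=(z,w)$ is transcendental. Let $R_0$ be the field of real algebraic numbers, and let $\mathcal V$ be the smallest affine variety over $R_0$ containing $p$. The following equations hold on all of $\mathcal V$:
\begin{itemize}
\item $\ip zz=\ip ww=1$;
\item every coincidence $\ip{\g z}w=\ip{\g'z}w$ that holds at $p$;
\item the vanishing of the minors expressing \eqref{eq:dep}, if this holds at $p$.
\end{itemize}
So every real point $p'=(z',w')$ of $\mathcal V$ close to $p$ is a pair of points of $\bH^n$. It inherits \eqref{eq:dep}, and its counting function satisfies $D'(X)\le D(CX)$.

As $p$ is a generic point of $\mathcal V$, it is a smooth point at which $dt\ne0$. Take a small box about $p$ with rational corners. The values of $t$ on the real points of $\mathcal V$ in this box contain an interval. Since $R_0$ is real closed, Tarski's transfer principle shows that each algebraic number in this interval is attained at a point of $\mathcal V(R_0)$ in the box. We thus obtain algebraic pairs $p'$ with a coordinate of arbitrarily large degree.

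Applying \eqref{eq:lower} to one such pair gives $D(X)\ge X^{1-o(1)}$, which completes the proof of the first assertion of the theorem. If (a) held at $p$, it would hold at every $p'$, contradicting \eqref{eq:degree}. So (a) forces $z$ and $w$ to be algebraic, and \S\ref{sec:algebraic} shows that (a) implies (d) in general.

\subsection{The converse}\

Assume (d). Let $\G_0$ be a finite index subgroup of $\G$ preserving an $\cO_k$-lattice $\Lambda\subset V_k$. Every finite index subgroup of $\G_0$ spans $\End(V_k)$ over $k$. So $\G$ normalizes this algebra, and hence permutes the rational points.

Write $\G=\bigcup_i\G_0\g_i$, a finite union. Choose $z_i,w'\in\Lambda$ proportional to $\g_iz$ and $w$, respectively. Then $\cD$ is a finite union of dilates of the sets
$$
\{q(\g z_i,w'):\g\in\G_0\}.
$$
Each of these sets lies in a fractional ideal of $k$. It is bounded at every other real place, because $q$ is definite there. Taking norms, we see that its distinct elements are at distance $\gg1$. This proves (c). Clearly (c) implies (b), and (b) implies (a) in view of the lower bound on $D(X)$. \qed

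\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

Suppose that $z$ lies on the axis of a loxodromic element $\g\in\G$. The points $z$, $\g z$, and $\g^2z$ are distinct and lie on one geodesic, so they are linearly dependent. As $n\ge3$, condition \eqref{eq:dep} holds for $w=z$. If $\kappa(z,z)=1$, then Theorem \ref{thm:1} shows that $\G$ is arithmetic of simplest type.

Conversely, let $\G$ be arithmetic of simplest type. Let $z$ be a rational point, proportional to $z'\in V_k$. Choose a nonzero $e\in V_k$ orthogonal to $z'$, such that $-q(z',z')q(e,e)$ is not a square in $k$. If $k\ne\Q$, any $e$ will do, since this number is negative at the other real places. If $k=\Q$, such an $e$ exists because a nondegenerate rational form of dimension at least two represents more than one square class.

The special orthogonal group of the plane $kz'+ke$ is the group of norm one elements of a quadratic extension $k'/k$. This extension splits at the given real place of $k$, and at no other archimedean place. By Dirichlet's unit theorem, $k'$ contains a unit of infinite order and relative norm one. Extend the corresponding isometry by the identity on the orthogonal complement of the plane. It preserves an $\cO_k$-lattice in $V_k$, so some positive power of it lies in $\G$. This power is loxodromic, with axis through $z$. Finally, $\kappa(z,z)=1$ by Theorem \ref{thm:1}. \qed

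\end{document}
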